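# The Graham–Häggkvist conjecture for expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham and Häggkvist conjectured in 1989 that every $2m$-regular graph can be decomposed into copies of any tree with $m$ edges. Ringel's conjecture is the case of the complete graph. We prove the Graham–Häggkvist conjecture, for large $m$ and all trees, in every graph whose degree is at least polylogarithmic in its order and whose normalised spectral gap is at least $m^{-c}$. Here $c>0$ is an absolute constant.

## 1. Introduction

A *decomposition* of a graph $G$ into a graph $T$ is a partition of $E(G)$ into copies of $T$. Problems of this kind are among the oldest in combinatorics, and they are especially delicate when the size of $T$ is comparable to the degrees of $G$. In 1963, Ringel [18] conjectured that $K_{2m+1}$ can be decomposed into any tree with $m$ edges. For large $m$, this was proved for bounded degree trees by Joos, Kim, Kühn and Osthus [12]. It was then proved for all trees by Montgomery, Pokrovskiy and Sudakov [17] and, independently, by Keevash and Staden [14].

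The proof in [17] rotates a single copy of the tree, and so depends on the symmetry of the complete graph. It has long been believed that only the degree should matter (see [9] and the survey [8]).

**Conjecture 1.1 (Graham and Häggkvist).** *Every $2m$-regular graph can be decomposed into any tree with $m$ edges.*

The conjecture is known when the girth of the graph exceeds the diameter of the tree, and for some special trees (see [9, 11]). The strongest result for arbitrary trees is that of Keevash and Staden [14], which covers quasirandom graphs of constant density. Less is known in sparse graphs. Ferber and Samotij [6] found almost perfect packings of trees of restricted degree in random graphs. Montgomery, Müyesser, Pokrovskiy and Sudakov [16] found almost perfect packings of long paths in regular graphs. The proof of the Barát–Thomassen conjecture [4] gives exact decompositions, but needs degrees far larger than $m$.

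We prove Conjecture 1.1 under a weak expansion condition. For a regular graph $G$, let $\lambda(G)$ be the largest absolute value of its eigenvalues other than the first.

**Theorem 1.2.** *There is $c>0$ such that the following holds for all sufficiently large $m$. Let $G$ be a $2m$-regular graph on $n\le \exp(m^c)$ vertices with $\lambda(G)\le(1-m^{-c})2m$. Then $G$ can be decomposed into any tree with $m$ edges.*

There is no restriction on the tree. The host graph may have any degree from polylogarithmic to $n-1$, and its normalised spectral gap may tend to zero. The theorem contains Ringel's conjecture for large $m$ and the regular case of [14], and uses neither. Since $\lambda(G)\le n-2m$, it also applies to every $2m$-regular graph on at most $(4-\varepsilon)m$ vertices. It does not settle Conjecture 1.1 in full; Section 9 describes what remains.

Several of our ideas come from earlier work. The division into three cases follows [14, 17]. We place high degree vertices using perfect matchings and cyclic shifts, as in [14]. We pack copies one at a time at random, as in [2], using martingale weights in the tradition of Kahn [13]. Finishing with leaves by orienting the leftover graph comes from [1]. Our treatment of long paths is a form of iterative absorption [3]. Like Bucić and Montgomery [5], we join up the paths of a Lovász decomposition through a reserved expander.

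## 2. Proof outline

Fix $G$ as in Theorem 1.2 and a tree $T$ with $m$ edges. Put
$$V=V(G),\qquad d=2m,\qquad \gamma=m^{-c},\qquad J=\lceil m^{3c}\rceil .$$
Every parameter below is a fixed power of $m$, rounded where necessary. We write $a\ll b$ if $a\le b^C$ for a sufficiently large absolute constant $C$. Fix
$$1/J\gg\alpha\gg\beta_1\gg\dots\gg\beta_{10},\qquad \Delta=\beta_9m,$$
leaving room between $1/J$ and $\alpha$ for the parameters of Section 8. Take $c$ so small that all the parameters in our hierarchies lie between $m^{-1/1000}$ and $m^{1/1000}$.

We need $n$ edge-disjoint copies of $T$. We write $f_i(x)$ for the image of $x$ in copy $i$.

### 2.1 The three cases

Let $S$ be the set of vertices of $T$ with degree at least $\Delta$, so that $|S|\le2/\beta_9$. Split the smallest subtree containing $S$ at its branch vertices and at the vertices of $S$. This gives at most $2|S|$ paths. The *core* $K$ consists of $S$, these branch vertices, and those of the paths with length at most $1/\beta_{10}$.

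On each longer path, take $\lfloor 1/(10J\beta_{10})\rfloor$ disjoint subpaths of length $3J+2$ which avoid its first two and last two vertices. Choose the one from whose interior the fewest vertices of $T$ hang. This subpath, with the subtrees hanging from its interior, is a *connector*. We have $|K|\le\beta_{10}^{-2}$, and the connectors have at most $\beta_9m$ vertices in total.

Call a leaf *loose* if it is not in a connector and not adjacent to $K$. One of the following holds.

- **Case A.** $T$ has at least $\beta_2m$ loose leaves.
- **Case B.** $T$ has at most $\alpha m$ leaves.
- **Case C.** $T$ has fewer than $\beta_2m$ loose leaves, and at least $\alpha m/2$ leaves adjacent to $K$.

We prove Theorem 1.2 in these cases in Sections 6, 8 and 7 respectively.

### 2.2 The methods

**M1. Packing most of each tree (Section 4).** A random walk from one vertex need not reach most of a sparse graph quickly, and it may revisit vertices often. We therefore embed each copy by a weighted self-avoiding walk. Its weights are martingales, which cancels the bias caused by avoiding used vertices. Expansion stops the remaining errors from accumulating along the tree.

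**M2. High degree vertices (Sections 5–7).** Each vertex of $G$ hosts each vertex of the core exactly once. The neighbours of different core vertices go into disjoint sets, arranged by a random labelling of a cyclic group. We then finish with leaves, using random matchings in Case A and Galvin's theorem in Case C.

**M3. Trees with few leaves (Section 8).** We leave gaps in the bare paths of some copies. The leftover edges are cut into paths and spliced into these gaps, using a much smaller reserved graph. We repeat this with what is left of the reserve. After boundedly many rounds, a single leaf of $T$ is enough to finish.

## 3. Preliminary results and observations

### 3.1 Notation and probabilistic tools

Asymptotic notation refers to $m\to\infty$. We identify a weighted graph with its adjacency matrix, and $\|\cdot\|$ is the operator norm.

*With high probability* (whp) means with probability $1-n^{-\omega(1)}$. As $\log n\le J^{1/3}$, a failure probability of $e^{-\Omega(J)}$ suffices, and we may take union bounds over $n^{O(1)}$ events. We stop a process if an event of probability $n^{-\omega(1)}$ occurs. This changes the expectations we consider by $n^{-\omega(1)}$, which we ignore.

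We use McDiarmid's inequality and Chernoff's bounds. The latter also hold for nonnegative weighted sums over a uniformly random injection, by negative association. The following is a consequence of Freedman's inequality for matrices [19].

**Lemma 3.1.** *Let $(M_t)$ be a martingale of real matrices of dimensions $n^{O(1)}$, whose increments $X_t$ satisfy $\|X_t\|\le b$. Suppose that $\sum_t\mathbb E(X_tX_t^T\mid\text{past})$ and $\sum_t\mathbb E(X_t^TX_t\mid\text{past})$ have norm at most $v$. Then whp $\|M_t-M_0\|=O(\sqrt{vJ}+bJ)$ for all $t$.*

### 3.2 Expanders

The *gap* of a weighted graph is $1$ minus the second singular value of its degree-normalised adjacency matrix. For a graph with a specified bipartition we use the biadjacency matrix. An *expander* is a graph with gap $\Omega(\gamma)$. We use three standard facts.

- **(E1)** Changing an $o(\gamma)$ fraction of the weight at each vertex of an expander gives an expander.
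- **(E2)** The random walk $P$ on a non-bipartite expander satisfies $P^t(u,v)=(1\pm1/n)\pi(v)$ for $t\ge J$, where $\pi$ is stationary. (Our weights are always polynomially bounded above and below.)
- **(E3)** In a graph with gap $g$, we have $e(X,X^c)\ge\frac g2\min(\operatorname{vol}X,\operatorname{vol}X^c)$.

**Lemma 3.2.** *Give the vertices of $G$ independent, identically distributed labels. Let $A$ and $B$ consist of the vertices whose labels lie in two given sets, of probabilities $a,b\ge m^{-1/100}$. Form $H$ by keeping each edge independently with probability $p$, where $pd\min(a,b)\ge J^{10}$. Then whp*
$$\|H[A,B]-\tfrac{pd}{n}\mathbf 1\mathbf 1^T\|\le(1-\gamma/2)pd\sqrt{ab},$$
*and $H[A,B]$ is an expander. The same holds, with $p=1/2$, for the arcs from $A$ to $B$ in a random orientation of $G$.*

*Proof.* Let $M=G-\frac dn\mathbf 1\mathbf 1^T$ and $t=\lceil m^{1/10}\rceil$. We can couple the labels with a uniformly random partition into $t$ classes, so that $A$ and $B$ lie in unions of at most $at+2$ and $bt+2$ classes.

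The columns $M_v$ have squared norm at most $d$. For a class $C'$, Lemma 3.1 applied to $\sum_{v\in C'}M_vM_v^T$ gives
$$\|M[V,C']\|^2\le\big((1-\gamma)^2+O(1/t)\big)d^2/t.$$
The rows of $M[V,C']$ have squared norm at most $4d/t$. Given $C'$, any other class $C$ is a random subset of $V\setminus C'$ with density $1/(t-1)$. The same argument now gives
$$\|M[C,C']\|\le(1-\gamma+O(1/t))d/t.$$
Diagonal blocks have norm at most $4d/t$, by their row sums. Hence $\|M[A,B]\|\le(1-\gamma+o(\gamma))d\sqrt{ab}$.

By Lemma 3.1, sampling or orienting the edges adds an error $O(\sqrt{Jpd\max(a,b)})$, which is $o(\gamma pd\sqrt{ab})$. The degrees on each side are equal up to a factor $1+o(\gamma)$ by Chernoff's bound, so $H[A,B]$ is an expander. ∎

### 3.3 Orientations and matchings

**Lemma 3.3.** *Let $H$ have gap $g$.*

1. *If $h:V(H)\to\mathbb Z$ has sum $e(H)$ and $h(v)=(1+o(g))d_H(v)/2$, then $H$ has an orientation with out-degrees $h$.*
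2. *If $H$ is bipartite with equal parts, and all degrees are $(1+o(g))D$, then $H$ has a perfect matching.*

*Proof.* By Hakimi's theorem [10], the orientation exists if $h(X)\ge e(X)$ for all $X$. We have
$$h(X)-e(X)=\tfrac12e(X,X^c)+\sum_{v\in X}\big(h(v)-d_H(v)/2\big).$$
The sum over $X$ is minus the sum over $X^c$, so this is nonnegative by (E3).

For the second part, suppose $|N(X)|<|X|$ and let $Y=X\cup N(X)$. Then $e(Y,Y^c)=\operatorname{vol}N(X)-\operatorname{vol}X=o(g)\operatorname{vol}Y$. The same count on the complement gives $e(Y,Y^c)=o(g)\operatorname{vol}Y^c$. This contradicts (E3). ∎

**Lemma 3.4.** *Let $F$ be a rooted forest, and let $A_x\subseteq V$, for $x\in V(F)$, be sets of the same size $N\ge D$. Fix an orientation of $G$. Suppose that, whenever $x$ is the parent of $y$, the arcs from $A_x$ to $A_y$ form an expander with degrees $(1+o(\gamma))D$. If $|F|=o(\gamma D)$, then there are $N$ edge-disjoint copies of $F$ such that each map $i\mapsto f_i(x)$ is a bijection onto $A_x$.*

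*We may also forbid a graph of maximum degree $o(\gamma D)$. At each step we may forbid a set of pairs (copy, vertex) containing each copy and each vertex $o(\gamma D)$ times.*

*Proof.* Embed one vertex $y$ at a time in all the copies, parents first. Identify the copies with $A_x$, where $x$ is the parent of $y$. Delete the arcs that are used or forbidden, or that lead to a vertex already in the copy or forbidden for it. Each vertex lies in at most $|F|$ copies and $2|F|$ used edges. We have therefore deleted $o(\gamma D)$ arcs at each vertex, and Lemma 3.3 gives a perfect matching. For a root, start instead from a complete bipartite graph. ∎

### 3.4 Connecting two vertices

**Lemma 3.5.** *Let $z$ be a weighted graph on $V$, and let $z[Z]$ be an expander. For $v\in Z$, put $P(u,v)=z(uv)/\sum_{w\in Z}z(uw)$. Let $a\ne b$, and suppose that $P(u,v)\le\kappa$ for all $u\in Z\cup\{a,b\}$.*

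*Let $C$ be a tree with two specified leaves, its ends, at distance at least $3J+2$. Let $X\subseteq V$ satisfy $(|C|+|X|)\kappa=o(J^{-2})$.*

*Then there is a random embedding of $C$ taking its ends to $a,b$ and its other vertices into $Z\setminus X$, with the following property. An edge at distance $j$ from the nearer end is mapped to $uv$ with probability*
$$O\Big(\sum_{w\in\{a,b\}}\big(P^j(w,u)P(u,v)+P^j(w,v)P(v,u)\big)\Big).$$

*Proof.* Embed the path between the ends from $a$, one vertex at a time, using $P$ conditioned on avoiding $X$, $b$ and the used vertices. Each conditioning increases probabilities by a factor $1+o(1/J)$. Stop at a vertex $a'$ when $3J+2$ edges remain.

Join $a'$ to $b$ by a walk of this length through $Z$. Choose it with probability proportional to the product of its edge weights, divided by the product of the degrees in $Z$ of its inner vertices. By (E2):

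- the law of its first $2J$ steps is at most $O(1)$ times that of the walk from $a'$;
- the same holds for its last $2J$ steps and the walk from $b$;
- two of its vertices at least $J$ apart have joint law at most $O(1)$ times that given by independent walks from $a'$ and $b$.

It therefore repeats a vertex, or meets $X$ or a used vertex, with probability $O(J(|C|+|X|)\kappa)=o(1)$. Condition on this not happening. Embed the rest of $C$ one vertex at a time, as in the first stage.

To obtain the bound, look back at most $J+1$ steps from the given edge. Either we reach an end, or (E2) applies. ∎

### 3.5 Two classical theorems

**Theorem 3.6 (Galvin [7]).** *If each edge of a bipartite multigraph of maximum degree $D$ has a list of $D$ colours, then there is a proper edge-colouring from these lists.*

**Theorem 3.7 (Lovász [15]).** *Every graph has a decomposition into paths in which each vertex is an end of at most two paths.*

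Lovász's theorem gives exactly one path ending at each vertex when all degrees are odd. The form above follows by temporarily adding a pendant edge at each vertex of even degree.

## 4. Randomized packing

In this section $1/q\le\varepsilon\ll\eta\ll1/J$ and $\Delta\le\varepsilon^{20}m$. We put $\delta=\sqrt\varepsilon$, and $\tilde O$ hides factors $\eta^{-O(1)}$.

### 4.1 The packing lemma

We are given a spanning subgraph $H$ of $G$ and $N$ copies, where $\eta n\le N\le n$. The copies are partitioned into *types* $I_\tau$, each of size at least $n/2q$. Each type has the following data.

- Disjoint *zones* $W_\tau,B_\tau\subseteq V$, each of size at least $\eta n$.
- A rooted forest $F_\tau$ on at most $m+1$ vertices. Each root is either *free* or belongs to a *bundle*. For each bundle $X$, each $i\in I_\tau$ has a *list* $L_{i,X}\subseteq V$ of size at least $\max(|X|,m^{0.99})$. The lists of a copy are disjoint from each other and from its zones.
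- Connectors, which are trees with two ends at distance $3J+2$. The ends are vertices of $F_\tau$ outside the bundles. We also allow a connector to be a path with one such end, whose other end is a *fixed* vertex of $G$ outside the zones. This fixed vertex may depend on the copy.

All degrees in the forests and connectors are at most $\Delta$. We will embed each bundle into its list, the rest of $F_\tau$ into $W_\tau$, and the interiors of the connectors into $B_\tau$.

Let $d_\tau(u)=|N_H(u)\cap W_\tau|$ and $P_\tau(u,v)=\mathbf 1[uv\in H]/d_\tau(u)$. Restricted to $v\in W_\tau$, this is a random walk; let $\pi_\tau$ be its stationary law.

For $x$ in a bundle $X$, let $\nu_{\tau,x}$ be the law of a uniform vertex of $L_{i,X}$, for uniform $i\in I_\tau$. For other $x$, let $\nu_{\tau,x}=\pi_\tau$. Writing $c(x)$ for the number of children of $x$, define, for $uv\in H$,
$$\operatorname{load}(uv)=\sum_\tau|I_\tau|\sum_{x\in F_\tau}c(x)\left(\frac{\nu_{\tau,x}(u)\mathbf 1[v\in W_\tau]}{d_\tau(u)}+\frac{\nu_{\tau,x}(v)\mathbf 1[u\in W_\tau]}{d_\tau(v)}\right).$$

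We assume the following for each type.

- **(P1)** $H[W_\tau]$ and $H[B_\tau]$ are expanders. Vertices of $W_\tau$ and of the lists have at least $\eta d$ neighbours in $W_\tau$. Vertices of $W_\tau\cup B_\tau$, and fixed ends, have at least $\eta d$ neighbours in $B_\tau$.
- **(P2)** There is $\psi$ such that $\sum_u\nu(u)P_\tau(u,w)\le\psi$ for all $w\in V$ and each of the following laws $\nu$: the law $\pi_\tau$; the uniform law on a list; the law of one step into $W_\tau$ from a vertex other than $w$ in $W_\tau$ or in a list. Moreover, $F_\tau$ has at most $(1-\eta)/\psi$ vertices outside its bundles.
- **(P3)** For $x$ in a bundle, $\nu_{\tau,x}\le q^2/n$, and $\nu_{\tau,x}P_\tau=(1\pm\varepsilon)\pi_\tau$ on $W_\tau$.
- **(P4)** Every edge has load at most $1-\eta$.
- **(P5)** The connectors of a copy have at most $\varepsilon^3m$ vertices in total. No vertex is a fixed end more than $m/q^4$ times over all the copies.

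**Lemma 4.1.** *There is a random process which whp embeds all the copies edge-disjointly in $H$. It produces weights $z$, with $z(e)=0$ for used edges and $z(e)=(1\pm\delta)/(1-\operatorname{load}(e))$ for unused edges.*

*Statements (R1)–(R4) hold whp for any $n^{O(1)}$ choices, fixed in advance, of the objects in them. Here $a$ is a function from $V(F_\tau)$ to $[0,\Delta]$ with sum at most $m$.*

- **(R1)** *For $u\in V$ and $A\subseteq V$, we have $\sum_{v\in A}z(uv)=|N_H(u)\cap A|\pm\delta d$.*
- **(R2)** *For $H'\subseteq H$, we have $\|z|_{H'}-H'\|\le\delta d$.*
- **(R3)** *For $u\in V$ and a set $\mathcal T$ of types,*
$$\sum_{\tau\in\mathcal T}\sum_{i\in I_\tau}\sum_xa(x)\mathbf 1[f_i(x)=u]=\sum_{\tau\in\mathcal T}|I_\tau|\sum_xa(x)\nu_{\tau,x}(u)\pm\delta m.$$
- **(R4)** *For $i\in I_\tau$ and $w$ outside its zones and lists,*
$$\sum_xa(x)\frac{z(f_i(x)w)}{d_\tau(f_i(x))}\le\psi\sum_xa(x)+\delta.$$

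*Furthermore:*

- **(R5)** *Bundles are placed by independent uniformly random injections. Each other vertex of a forest goes to any given vertex with conditional probability $\tilde O(1/d)$.*

### 4.2 The process

At each step we choose a copy and embed it as in Section 4.3. For the first $(1-\varepsilon)N$ steps, choose uniformly among the unembedded copies. Let $I'$ be the set then left. For $\varepsilon NJ$ further steps, choose uniformly from $I'$, and do nothing if the chosen copy is already embedded. Whp this reaches every copy.

The set from which we choose is always a uniformly random set of at least $\varepsilon N$ copies. By Chernoff's bound, whp it contains the types in the right proportions up to a factor $1\pm m^{-1/3}$. Similarly, it reproduces each bundle law $\nu_{\tau,x}$ to within $m^{-1/3}/n$ at every vertex.

Initially $z=1$ on $H$. Let $h(e)$ be the probability, given the past, that the current step uses $e$. After the step, multiply $z(e)$ by $\mathbf 1[e\text{ is not used}]/(1-h(e))$. Thus $z(e)$ is a martingale, and while $e$ is unused,
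$$\frac1{z(e)}=1-\sum_{\text{steps so far}}\frac{h(e)}{z(e)}.\tag{4.1}$$

We maintain the following, for $n^{O(1)}$ functions $\omega\ge0$ and subgraphs $H'$, and for all $u\neq w$. Write $\omega_u=\sum_{v\in N_H(u)}\omega(v)$.

- **(Z1)** $z\le2/\eta$.
- **(Z2)** $\sum_vz(uv)\omega(v)=\omega_u\pm\varepsilon^3(\omega_u+\varepsilon^{-10}\max\omega)$.
- **(Z3)** $\|z|_{H'}-H'\|\le\varepsilon^3d$.
- **(Z4)** $\sum_vz(uv)z(vw)\omega(v)\le\sum_{v\in N_H(u)\cap N_H(w)}\omega(v)+\varepsilon^2d\max\omega$.

Include among the functions $\omega$ the indicators of the zones and lists, the laws $\nu_{\tau,x}$, and their quotients by $d_\tau$.

Fix a type and drop the subscript $\tau$. Let $P$ and $\pi$ now denote the walk on $W$ with weights $z$, and its stationary law. By (Z1)–(Z4):

- $z[W]$ and $z[B]$ are expanders;
- all transition probabilities are $\tilde O(1/d)$;
- $\pi=(1\pm\varepsilon)\pi_\tau$;
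- (P2) holds for this walk with $\psi+\tilde O(\varepsilon/d)$ in place of $\psi$;
- (P3) holds for this walk with error $\tilde O(\varepsilon)$.

### 4.3 Embedding one copy

First place the bundles by uniformly random injections. Order the other vertices of $F$ with parents first. Let $K_y=\pi$ if $y$ is a free root, and $K_y=P(f(x),\cdot)$ if $y$ has parent $x$.

Give each $v\in W$ a weight $X(v)$, initially $1$. Place $y$ at $v$ with probability
$$K_y(v)X(v)/\Sigma_y,\qquad\text{where }\Sigma_y=\sum_wK_y(w)X(w).$$
Update $X$ by the same rule as $z$. Then $X(v)$ is a martingale, and $1/X(v)=1-\sum_yK_y(v)/\Sigma_y$ while $v$ is unused.

Suppose that $X\le2/\eta$ so far. Let $\nu$ be $\pi$ or one of the laws $P(u,\cdot)$, and let $g\ge0$ be one of $n^{O(1)}$ fixed functions. The sum below is a martingale with increments $\tilde O(\max g/d)$. Hence whp, at all times,
$$\sum_v\nu(v)X(v)g(v)=\sum_v\nu(v)g(v)\pm m^{-1/3}\max g.\tag{4.2}$$
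In particular, $\Sigma_y=1\pm m^{-1/3}$.

**The weights stay bounded.** Fix an unused vertex $w\in W$. The sum $\sum_yK_y(w)$ has a term $\pi(w)$ for each free root, and a term $c(x)P(f(x),w)$ for each placed vertex $x$.

If $x$ is outside the bundles, then by (4.2) and (P2) the conditional expectation of $P(f(x),w)$ is at most $\psi+\tilde O(\varepsilon/d)$. For $x$ in a bundle, (P2) gives the same bound on its mean. Each term is $\tilde O(\Delta/d)$, so whp the sum is at most $1-\eta+\tilde O(\varepsilon)$. Thus $X(w)$ never exceeds $2/\eta$.

Replacing $c(x)$ by $a(x)$ in this argument proves (R4), with error $\tilde O(\varepsilon)$, at the time the copy is embedded. Property (R5) is also clear.

**Claim 4.2.** *Conditioned on the past and the type, with the copy itself random, each $x\in V(F)$ satisfies*
$$\mathbb P(f(x)=u)=\nu_{\tau,x}(u)+\tilde O(\varepsilon/n).$$
*If $y$ is a child of $x$ and $v\in W$, then*
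$$\mathbb P(f(x)=u,\ f(y)=v)=P(u,v)\big(\nu_{\tau,x}(u)+\tilde O(\varepsilon/n)\big).$$

*Proof.* We use induction along the order, so all earlier vertices outside the bundles have laws $\tilde O(1/n)$. Let $\xi=X(v)-1$ or $\xi=X(v)X(v')-1$, for distinct $v,v'\in W$.

The expected absolute change of $\xi$ is $\tilde O(1/n)$ per step. Hence $\mathbb E|\xi|=\tilde O(m/n)$. In the first case $\xi$ is a martingale. In the second, its drift in a step is $\tilde O(1)$ times the product of the probabilities of choosing $v$ and $v'$. The total expected absolute drift is therefore $\tilde O(1/n)$.

We show that, for $u\in W$ and at any time after $x$ is placed,
$$\mathbb E[\xi\,P(f(x),u)]=\tilde O(m^{-1/3}/n).\tag{4.3}$$
Let $x_1=x$, let $x_{j+1}$ be the parent of $x_j$, and let $g_j=P^j(\cdot,u)$. Then $g_j=\tilde O(1/d)$.

After $x_j$ is placed, $\mathbb E[\xi g_j(f(x_j))]$ changes only through the drift. Now consider the step placing $x_j$. By (4.2), this expectation just after the step differs from $\mathbb E[\xi g_{j+1}(f(x_{j+1}))]$ just before it by
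$$\tilde O(m^{-1/3}/d)\,\mathbb E|\xi|+\tilde O(1/dn)=\tilde O(m^{-1/3}/n).$$
Repeat this at most $J+1$ times. If we reach a bundle, then $\xi=0$. If we reach a free root, the function is replaced by the constant $\pi(u)$. Otherwise it becomes $(1\pm1/n)\pi(u)$, by (E2). As $\mathbb E\xi=\tilde O(1/n)$, this proves (4.3).

A free root has law $(1+O(m^{-1/3}))\pi$, since $\mathbb EX(v)=1$. If $y$ is a child of $x$, then (4.3) gives
$$\mathbb P(f(y)=v)=\mathbb E[P(f(x),v)]+\tilde O(m^{-1/3}/n).$$
These errors sum to zero over $v$. Applying $P$ does not increase their maximum ratio to $\pi$, and by (E2) they become negligible after $J$ applications. Only the last $J$ errors therefore matter. With (P3), this gives the first assertion.

The second probability equals
$$(1+O(m^{-1/3}))P(u,v)\,\mathbb E\big[\mathbf 1[f(x)=u]X(v)\big].$$
As $X(v)$ is a martingale, we may evaluate it just after $x$ is placed. If $x$ is in a bundle, then $X(v)=1$ at that time. Otherwise the expectation is $(1+O(m^{-1/3}))\mathbb E[K_x(u)X(u)X(v)]$, evaluated just before $x$ is placed. Now apply (4.3), or the bound on $\mathbb E\xi$ if $x$ is a free root. ∎

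Finally, embed the connectors one at a time, using Lemma 3.5 with weights $z$ and $Z=B$. Their ends in $W$ have laws $\tilde O(1/n)$. The expected number of fixed ends at any vertex is $\tilde O(m/(\varepsilon q^4n))$. By (P5), the probability that a connector uses $e$ in this step is
$$\tilde O(\varepsilon^3z(e)/n).\tag{4.4}$$

### 4.4 Proof of Lemma 4.1

By Claim 4.2 and (4.4), during the first $(1-\varepsilon)N$ steps,
$$h(e)/z(e)=(\operatorname{load}(e)+\tilde O(\varepsilon))/N.$$
The same expression is an upper bound in later steps. Thus (4.1) gives (Z1) and the stated final value of $z$.

The sum in (Z2) is a martingale. A copy has at most one vertex at $u$. Apart from at most two edges, the edges of the copy at $u$ lead to at most $\Delta$ children. Each child chooses any given neighbour of $u$ with conditional probability $\tilde O(1/d)$. Put $M=\omega_u+\varepsilon^{-10}\max\omega$. Whp each increment is at most $\varepsilon^9M$, and the conditional expectations of the absolute increments sum to $\tilde O(M)$. Lemma 3.1 gives (Z2).

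For (Z3), the increments have absolute row sums $\tilde O(\Delta)$. The quadratic variation has absolute row sums $\tilde O(\Delta d)$. So Lemma 3.1 applies again.

For (Z4), the upward drift of $z(uv)z(vw)$ is $\tilde O(1)$ times the probability that both edges are used in the step. If both are forest edges, then the later one leads from $v$ to a child. This probability is therefore $\tilde O(\Delta/dn)$. By (4.4), connectors add $\tilde O(\varepsilon^3/n)$. The total drift of the sum in (Z4) is thus $\tilde O(\varepsilon^3d\max\omega)$. Its martingale part has increments $\tilde O(\Delta\max\omega)$, and is bounded as for (Z2).

Hence (Z1)–(Z4) hold throughout whp, which gives (R1) and (R2). Claim 4.2 and Lemma 3.1 give (R3), since each step changes its left side by at most $\Delta$.

We proved (R4) at the time when copy $i$ is embedded. From then on, its left side is a martingale of the form in (Z2), at the vertex $w$. The same argument shows that it changes by $\tilde O(\varepsilon^3)$. ∎

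## 5. The high degree vertices

In this section $T$ is in Case A or C. We embed all of $T$ except for $\sigma m$ *flexible* leaves. Choose an odd integer $q$ with $1/q\ll\beta_{10}$, and put $r_0=\lceil mq^{-1/10}\rceil$. If $K\ne\emptyset$, fix $x^*\in S$.

In Case A, the flexible leaves are loose leaves, with $\sigma$ as in the table below. In Case C, they are all the leaves adjacent to $K$, with one exception: we keep up to $r_0$ of those at $x^*$, so that $x^*$ has at least $r_0$ non-flexible neighbours outside $K$. In this case $\sigma\ge\alpha/3$.

Delete $K$, the interiors of the connectors, and the flexible leaves, to get a forest $F$. If $K=\emptyset$, give $F$ one free root. Otherwise, each component of $F$ has exactly one vertex adjacent to $K$, which we make its root. The roots adjacent to $x\in K$ form the bundle $X_x$. Put
$$r_x=\max(|X_x|,r_0),\qquad r=\sum_{x\in K}r_x.$$
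In Case C, each root that is not a leaf of $T$ lies above a loose leaf or the end of a connector. So in this case $r\le2\beta_2m$.

We use the following parameters.

| | $\rho$ | $\sigma$ | $\varepsilon$ | $\eta$ | $s$ |
|---|---|---|---|---|---|
| Case A, $r\le\beta_5m$ | $\beta_3$ | $\beta_4$ | $\beta_5^{1/3}$ | $\sigma^2$ | $1/2$ |
| Case A, $r>\beta_5m$ | $\beta_6$ | $\beta_7$ | $\beta_8$ | $\sigma^2$ | $1$ |
| Case C | $\beta_1$ | as above | $\beta_2^{1/3}$ | $\rho^2$ | $\rho$ |

### 5.1 Classes and zones

If $K=\emptyset$, label every element of $\mathbb Z_q$ *open*. Otherwise leave $0$ unlabelled. Independently for each pair $\{g,-g\}$ of nonzero elements, order the pair at random, choose $x\in K$ with probability $r_x/r$, and label the pair as follows.

- In Case A, use $(x,\text{open})$ with probability $s$, and $(\text{open},\text{open})$ otherwise.
- In Case C, use $(\text{leaf},x)$ with probability $\rho$, $(\text{leaf},\text{leaf})$ with probability $\rho$, and $(\text{leaf},\text{open})$ otherwise.

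Let $D_x$, $O$ and $\Lambda$ be the sets of elements labelled $x$, open and leaf. Let $D$ be the union of the sets $D_x$ with $|X_x|<r_0$.

By McDiarmid's inequality, whp each of these sets has its expected size up to $q^{0.6}$. In particular, $|D_x|=sqr_x/2r\pm q^{0.6}\ge q^{0.89}$. Also, for any two of these sets $A,A'$ and any $g\ne0$,
$$|A\cap(g+A')|,\ |A\cap(g-A')|=|A||A'|/q\pm q^{0.6}.\tag{5.1}$$

Partition $V$ uniformly at random into *classes* $V_\tau$, for $\tau\in\mathbb Z_q$. Write $V_A=\bigcup_{\tau\in A}V_\tau$. There will be $|V_\tau|$ copies of type $\tau$.

Independently for each $\tau$ and each vertex of $V_{\tau+O}$, put that vertex in $Y_\tau$ with probability $\rho$, in $B_\tau$ with probability $\rho$, and in $W_\tau$ otherwise. The densities of $Y_\tau$ and $W_\tau$ are about
$$y=\rho|O|/q\qquad\text{and}\qquad\varphi=(1-2\rho)|O|/q.$$

### 5.2 The core and the lists

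If $K=\emptyset$, put $H=G$ and skip this subsection.

Order each class $V_\tau$ cyclically at random, and split it into ten nearly equal arcs. For each arc $A$, apply Lemma 3.4 to $T[K]$, avoiding the edges used for earlier arcs. Take $A_{x^*}=A$. For $x\ne x^*$, take $A_x$ to be $A$ shifted forward by $\lfloor|V_\tau|/5\rfloor$ places.

The hypotheses follow from Lemma 3.2. Indeed, if we generate the order by uniform labels, then each arc lies between two label intervals whose lengths differ by $O(m^{-1/3})$.

Each $x\in K$ is now mapped bijectively onto $V_\tau$ by the copies of type $\tau$. In each copy, the rest of the core lies less than half a circle ahead of $x^*$.

Next we construct a list $L_{i,x}$ for each bundle. Consider an unused edge $uv$ inside a class, where $v$ is at most half a circle behind $u$, breaking ties arbitrarily. Put $v$ in $L_{i,x^*}$ for the copy $i$ with $f_i(x^*)=u$. The vertex $v$ is not in the core of that copy. Each such list receives at most $2d/q=O(q^{-0.9}r_0)$ vertices, and every edge inside a class is now accounted for.

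Give the edges between classes independent uniform marks in $[0,1]$. For $i$ of type $\tau$ and $x\in K$, fill $L_{i,x}$ up to size $r_x$ with the neighbours of $f_i(x)$ in $V_{\tau+D_x}$ whose edges have the smallest marks. Each edge is eligible for at most one list.

Put $\theta=r/sm$. By Chernoff's bound, every list takes the eligible edges with marks up to $(1\pm q^{-1/5})\theta$. There are enough eligible edges: in the second row of the table $\theta\le1-\sigma/2$, and in the other rows $\theta\le\varepsilon^2/2$.

Let $H$ consist of the edges between classes that were not put in a list.

### 5.3 Applying the packing lemma

Let $p=1-\theta$ in the second row of the table, and $p=1$ otherwise. Apart from edges inside classes, $H$ lies between two binomial random subgraphs of $G$ with densities $(1\pm\varepsilon^2)p$.

Lemma 3.2 and Chernoff's bound give (P1), and they give the following whp.

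- $d_\tau(u)=(1+O(\varepsilon^2))p\varphi d$.
- Two vertices have at most $(1+O(\varepsilon^2))p^2\varphi d$ common neighbours in $W_\tau$.
- Each vertex has at most $(1+O(\varepsilon^2))p|L|$ neighbours in each list $L$.

So we may take $\psi=(1+\varepsilon)/\varphi d$ in (P2). Its last condition holds in each row of the table:

- in the first row, $\varphi\ge0.7$;
- in the second, $\varphi d\ge(1-3\rho)m$, $e(F)\le(1-\beta_5)m$ and $\rho\ll\beta_5$;
- in the third, $\varphi d\ge(1-5\rho)m$, $e(F)\le(1-\alpha/3)m$ and $\rho\ll\alpha$.

For a root in $X_x$, the law $\nu_{\tau,\cdot}$ is uniform on $V_{\tau+D_x}$ up to a factor $1\pm q^{-1/6}$. When $x=x^*$, it has in addition mass $O(q^{0.1}/n)$ at each vertex of $V_\tau$, which is negligible in all the estimates below. This gives (P3).

Let $uv\in E(G)$, with $u,v$ in different classes unless $K=\emptyset$. By (5.1) and Chernoff's bound over the types, every $x\in V(F)$ satisfies
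$$\begin{aligned}\sum_\tau|I_\tau|\nu_{\tau,x}(u)\mathbf 1[v\in W_\tau]&=(1+O(\varepsilon^2))\varphi,\\ \sum_\tau|I_\tau|\nu_{\tau,x}(u)\mathbf 1[v\in Y_\tau]&=(1+O(\varepsilon^2))y.\end{aligned}\tag{5.2}$$
Similarly, $\sum_\tau|I_\tau|\nu_{\tau,x}(u)=1+O(\varepsilon^2)$.

Thus every edge of $H$ has load $(1+O(\varepsilon^2))e(F)/pm$. Since $e(F)=(p-\sigma+O(\varepsilon^2))m$, this is $1-\sigma/p+O(\varepsilon^2/p)$. So (P4) holds, and (P5) holds by Section 2.1.

Apply Lemma 4.1, and join each bundle to its core vertex. We have embedded $n$ edge-disjoint copies of $T$ without the flexible leaves. A copy of type $\tau$ avoids $Y_\tau$ and $V_{\tau+\Lambda}$.

Let $Q$ be the graph of unused edges, so that $e(Q)=\sigma mn$. It has no edge inside a class unless $K=\emptyset$. It consists of the unused edges of $H$, on which $z=(1+O(\delta))p/\sigma$, and some edges of $Q_0$. Here $Q_0$ is the graph of edges to those lists with $|X_x|<r_0$. It has maximum degree $O(|K|r_0)\le q^{-1/11}d$.

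A missing leaf of a copy is a *slot*, located at the image of its parent. Put $\delta'=\varepsilon^{1/3}$.

**Lemma 5.1.** *Whp the following hold.*

- **(Q1)** *$|N_Q(u)\cap A|=\sigma|N_G(u)\cap A|\pm\delta'd$ and $\|Q\cap G'-\sigma G'\|\le\delta'd$. This holds for all $u$, and for any $n^{O(1)}$ sets $A$ and graphs $G'\subseteq G$ determined by the labels, classes and zones.*
- **(Q2)** *In Case A, there are $\sigma m\pm\delta'm$ slots at each vertex $u$. If $uw\in Q$, then $y\sigma m\pm\delta'm$ of them have a type $\tau$ with $w\in Y_\tau$.*
- **(Q3)** *In Case A, if $i$ has type $\tau$ and $w\in Y_\tau$, then at most $3\sigma^2m$ slots of $i$ lie in $N_Q(w)$.*

*Proof.* Part (Q1) follows from (R1), (R2) and Lemma 3.1. Let $a(x)$ count the flexible leaves at $x$. Then (Q2) follows from (R3) and (5.2). By (R4), the unused edges of $H$ contribute $(1+o(1))\sigma^2m$ to the count in (Q3).

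It remains to consider $Q_0$. In Case A with $K\ne\emptyset$, we have $r\ge\Delta/2$, so $|D|\le q^{10/11}$. The classes of the ends of an edge of $Q_0$ differ by an element of $\pm D$. By (5.1), the set $N_{Q_0}(w)$ contains at most a $q^{-1/12}$ fraction of any list of type $\tau$. It also has size at most $q^{-1/11}d$. As $a\le\Delta$, property (R5) shows that whp it contains at most $\sigma^2m$ slots of $i$. ∎

## 6. Finishing in Case A

We first orient $Q$ so that the out-degree of each vertex equals its number of slots.

Let $Q'$ contain each edge of $Q$ independently with probability $\sqrt{\delta'}$, and orient the other edges at random. By (Q1) and Lemma 3.1, $Q'$ is an expander with degrees $(1+o(\gamma))\sqrt{\delta'}\sigma d$. By (Q2), the out-degree still needed at each vertex is within $O(\delta'd)$ of half its degree in $Q'$. Lemma 3.3 completes the orientation.

Write $O_u$ for the out-neighbourhood of $u$. By (Q1) and (5.1), for all types $\tau,\tau'$,
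$$|O_u\cap Y_\tau|=(1+o(1))y\sigma m,\qquad|O_u\cap Y_\tau\cap Y_{\tau'}|\ge(1-o(1))y^2\sigma m.\tag{6.1}$$

Now consider each pair $(i,w)$, where $i$ has type $\tau$ and $w\in Y_\tau$. Independently for each pair, *offer* $w$ to at most one slot of $i$. Each slot of $i$ at an in-neighbour of $w$ receives the offer with probability $1/(3\sigma^2m)$. This is possible by (Q3).

For each $u$, let $\Gamma_u$ be the bipartite graph of offers between the slots at $u$ and $O_u$. Its parts have the same size, $(1+o(1))\sigma m$. Let $A=\mathbb E\Gamma_u$ and $D_0=y/3\sigma$.

By (Q2) and (6.1), the row and column sums of $A$ are $(1+o(1))D_0$. By (6.1), every entry of $AA^T$ is at least $(1-o(1))D_0^2/\sigma m$. Hence the second singular value of $A$ is $o(D_0)$.

As $D_0\ge J^{10}$, Lemma 3.1 shows that whp $\Gamma_u$ has degrees $(1+o(1))D_0$ and gap $1-o(1)$. By Lemma 3.3, it has a perfect matching.

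Place the leaves according to these matchings. Every edge of $Q$ is used exactly once. The new leaves of a copy lie in its unused zone $Y_\tau$. They are distinct, because each pair $(i,w)$ made at most one offer. This proves Theorem 1.2 in Case A. ∎

## 7. Finishing in Case C

Let $E=\Lambda\cap(-\Lambda)$, so that $|E|=(1+o(1))\rho q$. Let $G^*$ consist of the edges of $G$ between classes differing by an element of $E$. Put $Q^*=Q\cap G^*$.

We claim that $Q^*$ is an expander. Let $C^*$ be the $0/1$ matrix of all pairs of vertices in classes differing by an element of $E$. Lemma 3.2, applied to each pair of classes, gives
$$\|G^*-\tfrac dnC^*\|\le(1-\gamma/2)|E|d/q.$$
The nontrivial Fourier coefficients of the random set $E$ are $O(q^{0.6})$, and the classes have size $(1\pm m^{-1/3})n/q$. So the second singular value of $\frac dnC^*$ is $o(\gamma|E|d/q)$. Thus $G^*$ is an expander with nearly equal degrees. By (Q1), so is $Q^*$.

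Each edge of $Q\setminus Q^*$ has exactly one orientation going from some $V_\tau$ to $V_{\tau+\Lambda}$. Give it this orientation. We have $|\Lambda\setminus E|+|E|/2=(q-1)/2$. By (Q1), the out-degree of each vertex $u$ so far is therefore
$$\sigma m-d_{Q^*}(u)/2+O(\delta'd).$$
By Lemma 3.3, we can orient $Q^*$ so that every out-degree in $Q$ is exactly $\sigma m$.

Form a bipartite multigraph between the copies and $V$, with an edge $iu$ for each slot of copy $i$ at $u$. Each core vertex was embedded bijectively, so this multigraph is $\sigma m$-regular. Give each slot at $u$ the list $N^+_Q(u)$, which has size $\sigma m$.

By Theorem 3.6, there is a proper colouring from these lists. Place each leaf at the colour of its slot. Properness at $u$ means that each out-edge of $u$ is used exactly once. Properness at $i$ means that the new leaves of copy $i$ are distinct. If $i$ has type $\tau$, then these leaves lie in $V_{\tau+\Lambda}$, which the rest of the copy avoids. This proves Theorem 1.2 in Case C. ∎

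## 8. The decomposition in Case B

In this section we choose new parameters satisfying
$$1/J\gg1/\ell\gg1/k\gg\sigma\gg\varepsilon\gg1/q\gg\alpha.$$
Put $\eta=\sigma^2$, $\zeta=J^{-2}$ and $L=\ell+6J+4$.

A path in $T$ is *bare* if its inner vertices have degree $2$. There are at most $2\alpha m$ maximal bare paths. Take those of length at least $\alpha^{-1/2}$, remove their first and last edges, and call the resulting paths *long*. There are at most $\sqrt\alpha\,m$ long paths.

Let $T_0$ be obtained by deleting the interiors of the long paths. Then $|T_0|=O(\sqrt\alpha\,m)$, and every vertex outside $T_0$ has degree $2$. Fix a leaf $x_1$ of $T$, with neighbour $x_0$. Both lie in $T_0$.

### 8.1 Setting up

Label the vertices of $G$ independently. Each lies in a set $U$ with probability $1/k$, in each of the *homes* $V_1,\dots,V_q$ with probability $(1-k^{-1/3})/q$, and in none of these otherwise.

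There are $|V_\tau|$ copies of type $\tau$, for each $\tau\in[q]$. The remaining $n_*=(1+o(1))k^{-1/3}n$ copies are *final*. Split them into further types of size $(1+o(1))n/q$.

**Reserves.** Choose edge-disjoint binomial random subgraphs $R_2,\dots,R_{s+1}$ of $G[U]$, where $s=O(1)$, and write $e_j=e(R_j)$. Choose their densities so that
$$e_{s+1}-n_*=(1+o(1))\zeta e_{s+1},$$
and so that consecutive terms of $e(G[U]),e_2,\dots,e_{s+1}$ have ratios between $\ell^{1/3}$ and $\ell^{2/5}$.

**Embedding $T_0$.** For each $\tau\in[q]$, use Lemma 3.4 to embed $T_0$ in the copies of type $\tau$, with $A_x=V_\tau$ for all $x$.

For the final copies, embed $T_0-x_1$ in batches of $|U|$ copies, with $A_x=U$, and discard the surplus from the last batch. Avoid the reserves and the earlier batches. Embed $x_0$ first, and then forbid copy $i$ from using the $R_{s+1}$-neighbours of $f_i(x_0)$. Lemma 3.4 permits all of this. Each vertex of $U$ hosts $x_0$ in $n_*/|U|\pm1$ final copies.

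Let $R_1$ consist of the edges of $G[U]$ that are neither used nor reserved, and let $e_1=e(R_1)$. By Lemma 3.2 and (E1), each $R_j$ is an expander. Its degrees are $(1+o(\gamma))D_j$, where $D_j=2e_j/|U|\ge k^{2/3}$. For $j\ge2$, the error is in fact $o(\zeta)$. For $j=1$, it is $O(\ell^{-1/3})$, which is also $o(\zeta)$.

Let $R_0$ contain each edge between $U$ and $V\setminus U$ independently with probability $\sqrt\sigma$.

**Holes.** Choose disjoint groups $\mathcal G_0,\dots,\mathcal G_s$ of non-final copies. Each is a union of types and has size $N_j=(1+o(1))n/\sqrt k$. These copies and the final copies are *special*.

Each copy in $\mathcal G_j$ will have $h_j$ *holes*, which are subpaths of length $L$ of its long paths. Write $H_j=h_jN_j$. We now fix numbers $E_j$ and $b_j$ satisfying
$$E_j=LH_j-b_{j+1}\quad(0\le j\le s),\qquad b_j=e_j-E_j\quad(1\le j\le s).\tag{8.1}$$
The holes of $\mathcal G_j$ will absorb $E_j$ leftover edges, using $b_{j+1}$ edges of $R_{j+1}$ to do so.

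- Start with $b_{s+1}=e_{s+1}-n_*$.
- For $j=s,\dots,2$, choose $h_j$ so that $E_j=(1-\zeta)e_j\pm LN_j$. Then $b_j=(1+o(1))\zeta e_j$.
- Put $h_0=\lceil\sigma^{1/4}m\rceil$.
- Choose $h_1$ so that $E_0=e(R_0)+10\sigma mn\pm LN_1$. Then $0\le b_1\le LH_0\le\zeta e_1$.

In each copy the holes have total length $O(mk^{-3/2})$. Arrange them consecutively in runs, in the same way for all copies in a group. Use at most one run on each long path, at distance at least $10J$ from its ends.

In each copy, map the ends of the holes to distinct uniformly random vertices of $U$. Whp each vertex is an end of $O(H_j/|U|)$ holes of $\mathcal G_j$, and an end of $O(k\sqrt\alpha\,m)$ runs.

### 8.2 Packing outside the holes

Each remaining stretch of a long path has both ends already embedded. Make its first and last $3J+2$ edges into connectors. The middle parts form the forest $F_\tau$, with free roots.

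For each type independently, put each vertex in $W_\tau$, $B_\tau$ or $Y_\tau$ with probabilities $0.8$, $0.1$ and $0.1$. Delete from these sets the home of the type, if it has one. If the type is special, delete $U$ as well.

Let $G^\circ$ consist of the unused edges outside $G[U]\cup R_0$. Let $t_1$ and $t_2$ be the total numbers of forest edges in the special and the non-special copies.

Once all forests and connectors are embedded, the copies will lack $L\sum_jH_j+n_*$ edges. By (8.1), this number equals $E_0+\sum_{j=1}^{s+1}e_j$. So exactly $E_0$ unused edges will lie outside $G[U]$. As the connectors have $o(\sigma mn)$ edges in total,
$$e(G^\circ)-t_1-t_2=(10+o(1))\sigma mn.\tag{8.2}$$

Choose $H^1\subseteq G^\circ$ at random. Keep each edge meeting $U$ with probability $\sigma$. Keep each other edge with a common probability, chosen so that $t_1/(1-\sigma)$ of them are kept in expectation. This probability is $(1+o(1))k^{-1/3}$. Put $H^2=G^\circ\setminus H^1$.

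We apply Lemma 4.1 to the special copies in $H^1$, and to the other copies in $H^2$. Let us check its conditions.

- (P1) follows from Lemma 3.2, (E1) and Chernoff's bound.
- (P2) holds with $\psi=(1+o(1))/(0.8d)$, by Chernoff's bound on degrees and codegrees.
- (P3) is vacuous.
- (P5) holds since $\alpha\ll1/q$.

For (P4), note that type $\tau$ contributes $|I_\tau|e(F_\tau)/e(H^j[W_\tau])$ to the load of each edge inside $W_\tau$. Apply Chernoff's bound over the types. In $H^1$, edges avoiding $U$ have load $1-\sigma+O(\varepsilon)$, and the other edges have load $0$. In $H^2$, all edges have load $t_2/e(H^2)+O(\varepsilon)$, which is $1-\Theta(\sigma)$ by (8.2).

The lemma embeds all the forests and connectors. By (R1), each vertex is left with $O(\sigma d)$ unused edges in $G^\circ$.

### 8.3 Filling holes

We will cut leftover edges into paths of length at most $\ell$ with both ends in $U$, which we call *pieces*. An assignment of pieces to distinct holes of $\mathcal G_j$ is *valid* if the following holds in each copy: its pieces are disjoint from each other and from the vertices already embedded in it.

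**Lemma 8.1.** *Let $0\le j\le s$. Suppose that pieces with $E_j$ edges in total are validly assigned to holes of $\mathcal G_j$. Suppose that each vertex is an end of $O(\zeta D_{j+1}/J)$ of these pieces and of the holes of $\mathcal G_j$. Then all the holes of $\mathcal G_j$ can be filled, using the pieces and exactly $b_{j+1}$ edges of $R_{j+1}$. At each vertex, $O(\zeta D_{j+1})$ edges of $R_{j+1}$ are used.*

*Proof.* A hole with a piece needs two paths from its ends to the ends of the piece. We can give both paths length at least $3J+2$, and the whole hole length $L$. A hole without a piece needs one path of length $L$. In total these paths have $LH_j-E_j=b_{j+1}$ edges.

Find them one at a time by Lemma 3.5, in the unused part of $R_{j+1}$. Each copy occupies at most $(L+1)h_j$ vertices of $U$. This is $O(\sqrt{\ell/k}\,D_{j+1})=o(D_{j+1}/J^2)$, as that lemma requires.

While $O(\zeta D_{j+1})$ edges have been used at each vertex, the unused graph is an expander. Since $\zeta=o(1/J)$, its transition probabilities over at most $J$ steps are at most twice those of $R_{j+1}$.

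Fix a vertex. Edges within distance $J$ of an end of their path contribute $O(\zeta D_{j+1})$ to the sum of the conditional expectations of its used degree. By (E2), the other edges contribute $O(b_{j+1}/|U|)=O(\zeta D_{j+1})$. Each path adds at most $2$ to this degree. So Lemma 3.1 shows that the degree bound holds throughout whp. ∎

### 8.4 Covering the edges outside $G[U]$

Let $Q$ be the graph of the $E_0$ unused edges outside $G[U]$. It contains $R_0$.

Every $w\notin U$ has even degree in $Q$. Indeed, any vertex of a copy placed at $w$ has had all its edges embedded. The vertices of odd degree in $T$ all lie in $T_0$. The vertex $w$ hosts either every vertex of $T_0$ exactly once, or none of them. Since $T$ has an even number of vertices of odd degree, the number of used edges at $w$ is even.

Each $w\notin U$ has $(1+o(1))\sqrt\sigma\,d/k$ edges in $R_0$, but only $O(\sigma d)$ other edges in $Q$. We can therefore extend each edge of $Q$ avoiding $U$ by an edge of $R_0$ at each end, to a path of length $3$. The remaining edges at each $w\notin U$ all go to $U$, and their number is even. Pair them into paths of length $2$.

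This decomposes $Q$ into pieces, each with at most two vertices outside $U$. Each vertex lies in $O(\sqrt\sigma\,d)$ pieces, and there are $o(H_0)$ pieces in total.

Assign these pieces greedily to holes of $\mathcal G_0$. For any piece, at least $N_0/200$ copies have its inner vertices in their unused zone $Y_\tau$. Only $O(\sqrt\sigma\,d+H_0/|U|)=o(N_0)$ copies meet it in an earlier piece or a hole end. Only $o(N_0)$ copies have no hole left. So a valid assignment exists.

As $\sigma\ll1/k$, Lemma 8.1 applies and fills the holes of $\mathcal G_0$.

### 8.5 Covering the reserves

Let $1\le j\le s$, and suppose that the holes of $\mathcal G_{j-1}$ have been filled. Exactly $e_j-b_j=E_j$ edges of $R_j$ are unused.

Decompose these edges into at most $|U|$ paths by Theorem 3.7. Cut each path into pieces at every $\ell$th vertex, with an independent uniformly random offset. Whp each vertex is an end of $O(D_j/\ell+J)$ pieces. It is also an end of $O(D_j/\ell)$ holes of $\mathcal G_j$. Since $D_j\le\sqrt\ell\,D_{j+1}$, these bounds suffice for Lemma 8.1.

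There are at most $E_j/\ell+2|U|$ pieces. This is at most $H_j$, because
$$H_j-\frac{E_j}\ell=\frac{b_{j+1}-(6J+4)E_j/\ell}{L}\ge\frac{b_{j+1}}{2L}\ge2|U|.$$

Assign the pieces to distinct holes so as to minimise the number of conflicts. A *conflict* is a piece meeting another piece, or a hole end, of the same copy.

Suppose that a piece $P$ in copy $i$ is in a conflict. Each vertex lies in $O(D_j)$ pieces and hole ends. Hence $O(Lh_jD_j)$ holes belong to a copy whose pieces or hole ends meet $P$. Likewise, $O(Lh_jD_j)$ holes contain a piece meeting the pieces or hole ends of $i$.

Both numbers are $o(H_j)$, since $LD_j=O(Ld/k)=o(N_j)$. Exchange $P$ with the contents of a hole of neither kind. This reduces the number of conflicts, a contradiction.

The assignment is therefore valid, and Lemma 8.1 fills the holes of $\mathcal G_j$.

### 8.6 The last leaf

All the holes are now filled. The only unused edges are $e_{s+1}-b_{s+1}=n_*$ edges of $R_{s+1}$. They form an expander on $U$ with degrees $(1+O(\zeta))2n_*/|U|$.

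As $\zeta=o(\gamma)$, Lemma 3.3 gives an orientation in which the out-degree of each $u\in U$ is the number of final copies with $f_i(x_0)=u$. Give each such copy its own out-edge, to serve as $x_0x_1$.

A final copy meets $U$ only in its image of $T_0-x_1$, and this image avoids the $R_{s+1}$-neighbours of $f_i(x_0)$. So each final copy is now a copy of $T$, and every edge of $G$ has been used exactly once. This proves Case B, and completes the proof of Theorem 1.2. ∎

## 9. Concluding remarks

Theorem 1.2 leaves three kinds of host graph untreated.

The first is graphs with more than $\exp(m^c)$ vertices, where our union bounds fail.

The second is graphs with an eigenvalue close to $-2m$, including bipartite graphs. Graham and Häggkvist also conjectured that every $m$-regular bipartite graph can be decomposed into any tree with $m$ edges. That problem lacks the spare vertices which we use in (P2).

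The third, and apparently the hardest, is graphs with sparse cuts. A very small cut constrains, modulo $m$, the sizes of the subtrees that cross it. These constraints seem to call for ideas beyond expansion.
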